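\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}

\title[Hard-edge universality for Jacobi processes]{A necessary and sufficient condition for hard-edge universality of Jacobi processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $\beta$-Jacobi and $\beta$-Laguerre processes with $N$ particles on the scale of single particles near a hard edge. For all $\beta\in]0,\infty]$, arbitrary starting points and arbitrary times, we determine when these processes are in local equilibrium for $N\to\infty$. The extreme particles converge to a universal stationary line ensemble, with marginals given by the stochastic Bessel operator, if and only if one explicit sum over the starting points tends to infinity. No regularity of the starting points is assumed.

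As consequences we obtain the optimal local relaxation time, the exact time after which the edge is in equilibrium for every starting point, and the limit laws of the smallest singular values of general deterministic matrices with Gaussian noise. The proof rests on a general principle: at a hard edge, a law of large numbers on a single mesoscopic scale already implies microscopic universality. We also give a version for noncompact Jacobi processes.
\end{abstract}

\maketitle

\section{Introduction}

The $\beta$-Laguerre and $\beta$-Jacobi ensembles of dimension $N$ have two kinds of limits for $N\to\infty$. Their empirical distributions converge to Marchenko-Pastur and Wachter laws. Their extreme particles at a hard edge converge to the eigenvalues of the stochastic Bessel operator; see Ram\'irez and Rider \cite{RR} for the Laguerre case, and Rider and Waters \cite{RW} for $\beta\ge1$ and a class of convex polynomial potentials. Auer, Voit and Woerner \cite{AVW} proved dynamical limit theorems of the first kind for Jacobi processes with general starting points. In this paper we prove the dynamical limit theorem of the second kind, and we determine exactly when it holds.

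The question goes back to Dyson \cite{Dy}, who predicted that such systems reach local equilibrium long before global equilibrium. For the bulk we refer to \cite{LSY, CNV, AL}, and for soft edges to \cite{AH, HZ, HXX}; in particular, \cite{HZ} treats the soft edges of Jacobi processes for all $\beta$. Much less is known at a hard edge. For $\beta=2$, Wu \cite{Wu} constructed the limit of Laguerre processes started in the origin. The closest earlier results are due to Che and Lopatto \cite{CL1, CL2}. They treat singular values of square real and complex matrices, that is, $\beta=1,2$. They assume that the initial density is bounded above and below on a mesoscopic window, and that the time exceeds the microscopic time by a factor $N^\delta$, and they obtain a polynomial rate. We are not aware of a published result for general $\beta$ or for Jacobi processes with general starting points.

We first describe the processes. Let $\kappa=\beta/2\in]0,\infty]$. In the normalization of \cite{AVW}, the Jacobi process on $\{-1\le x_1\le\dots\le x_N\le1\}$ with parameters $p,q$ solves
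\begin{equation}\label{jacobi}
dx_i=\sqrt{2(1-x_i^2)/\kappa}\;dB_i+\Bigl((p-q)-(p+q)x_i+2\sum_{j:\,j\ne i}\frac{1-x_ix_j}{x_i-x_j}\Bigr)dt .
\end{equation}
For $\kappa=\infty$ this is an ODE, the frozen process. We consider the edge $-1$ and put $\lambda_i:=(1+x_i)/2$. Then \eqref{jacobi} is the case $\eps=1$, $a=p-N$, $\omega=p+q-2N+2$ of the system
\begin{equation}\label{sde}
d\lambda_i=\sqrt{2\sigma(\lambda_i)/\kappa}\;dB_i+\Bigl(a+1-\omega\lambda_i+2\sum_{j:\,j\neq i}\frac{\sigma(\lambda_i)}{\lambda_i-\lambda_j}\Bigr)dt,\qquad \sigma(\lambda):=\lambda(1-\eps\lambda),
\end{equation}
where $0\le\lambda_1\le\dots\le\lambda_N$ and $\eps\lambda_N\le1$. The case $\eps=0$ gives the $\beta$-Laguerre processes, and $\eps<0$ gives the noncompact Jacobi processes. If $\lambda$ solves \eqref{sde}, then $c\lambda(t/c)$ solves \eqref{sde} with the parameters $\eps/c$, $\omega/c$.

Throughout the paper, $\kappa$ and $a>-1$ are fixed, and
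$$\gamma:=2(a+1)-1/\kappa\ge0 .$$
We say that \eqref{sde} is of \emph{compact type} if $\eps,\omega\ge0$ and if, for $\eps>0$, the parameter $\omega/\eps-a-2$ of the opposite edge satisfies the same conditions as $a$. For $\eps=1$ and $\kappa<\infty$ these are the conditions $k_2\ge0$, $k_1+k_2\ge0$ on the multiplicities in \cite{AVW}. There is then a unique strong solution for each starting point, also on the boundary; see the beginning of Section 3.

All limits in this paper are the following process. Convergence of line ensembles means that, for each $k$, the first $k$ lines converge in the topology of locally uniform convergence.

\begin{proposition}\label{limit}
For $n\to\infty$, the stationary solutions of \eqref{sde} with $N=n$, $\eps=0$, $\omega=1/n$ converge in distribution to a continuous stationary process $\Lambda=(\Lambda_i(t))_{i\ge1,\,t\in\R}$. For $\kappa<\infty$, the $\Lambda_i(0)$ are distributed as the eigenvalues of the stochastic Bessel operator of \cite{RR} with parameters $\beta,a$. For $\kappa=\infty$ we have $\Lambda_i\equiv j_{a,i}^2/4$, where the $j_{a,i}$ are the positive zeros of the Bessel function $J_a$.
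\end{proposition}

This is obtained along the way in Section 3. For $\beta=2$, $\Lambda$ is the Bessel line ensemble of \cite{Wu} up to normalization.

We now state the main result. For a system of compact type with starting point $\lambda(0)$ and for $y>0$, put
\begin{equation}\label{data}
\begin{gathered}
u(y):=\sum_{i=1}^N\frac{y}{y+\lambda_i(0)},\qquad w(y):=\sum_{i=1}^N\Bigl(\frac{y}{y+\lambda_i(0)}\Bigr)^2,\\
H(y):=\Bigl(\frac1y+\eps\Bigr)u(y)^2+\omega u(y),\qquad T(y):=\int_0^{u(y)}\frac{dv}{H(y)-\omega v-\eps v^2}.
\end{gathered}
\end{equation}
By Lemma \ref{det}, $T$ increases strictly from $T(0+)\ge0$ to $\infty$. Given a time $t_N>T(0+)$, we define $y_N$, $h_N$ and $D_N$ by
$$T(y_N)=t_N,\qquad h_N:=H(y_N),\qquad D_N:=w(y_N).$$
For $t_N\le T(0+)$ we put $D_N:=0$. Here $y_N$ is the initial point of the characteristic of the hydrodynamic equation which reaches the edge at time $t_N$. The number $D_N$ is a weighted count of the particles that start within distance $y_N$ of the edge.

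\begin{theorem}\label{main}
For $N\in\mathbb N$, let $\lambda^N$ be a solution of \eqref{sde} of compact type with arbitrary parameters $\eps_N,\omega_N$ and an arbitrary starting point, and let $t_N>0$. Then the following statements are equivalent.
\begin{enumerate}
\item[\rm(1)] $D_N\to\infty$.
\item[\rm(2)] There are $c_N>0$ with $c_Nt_N\to\infty$ such that $\bigl(c_N\lambda^N_i(t_N+t/c_N)\bigr)_{i\ge1,\,t\in\R}$ converges in distribution to $\Lambda$.
\end{enumerate}
In this case one can take $c_N=h_N$.
\end{theorem}

The starting points may form clusters, leave gaps, or lie far from the edge, and $q_N$ may grow at any speed. Neither condition (1) nor the scaling $h_N$ involves $\kappa$. Hence a Jacobi process is in local equilibrium at the edge exactly when its frozen version is. This is the microscopic counterpart of the observation in \cite{AVW} that the frozen process determines the limiting distributions.

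We mention two consequences. The first is Dyson's prediction on the optimal time scale. It needs an upper bound for only one of the starting points.

\begin{corollary}\label{short}
If $\lambda^N_{k_N}(0)\le k_Nt_N/2$ for some indices $k_N\to\infty$, then {\rm(1)} and {\rm(2)} hold. If $\eps=1$, $q_N=O(N)$, and $\lambda_k^N(0)\asymp(k/N)^2$ uniformly in $k\le N$, then {\rm(1)} and {\rm(2)} hold if and only if $N^2t_N\to\infty$.
\end{corollary}

The second gives the relaxation time of the edge in the worst case, together with its window.

\begin{corollary}\label{worst}
Consider \eqref{jacobi} with $p_N=N+a$. Put $\omega_N:=p_N+q_N-2N+2$ and $t_N^*:=\omega_N^{-1}\log(1+\omega_N/N)$. Then {\rm(2)} holds for all sequences of starting points if and only if
$$\sqrt N\,(N+\omega_N)\,(t_N-t_N^*)\to\infty .$$
\end{corollary}

For $q_N=O(N)$ the time $t_N^*$ has order $1/N$. The whole system needs a time of order $(\log N)/N$; see \cite{CA} for its cutoff.

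The usual route to such results passes through a local law, rigidity and homogenization \cite{LSY, CL1}. We need none of these. Theorem \ref{principle} shows that a law of large numbers on one scale $K\to\infty$, without any rate, implies convergence of the single particles. The reason is that a particle system which is close to $\Lambda$ on the scale $K$ gets trapped between two slightly dilated stationary systems after a time of order $K$. At a hard edge, a small dilation moves the first particles only slightly.

Several tools are taken from earlier work. Coupling by common Brownian motions is used for universality in \cite{BEYY, LSY, CL1}, and in \cite{La} to construct a limit as a Cauchy sequence. Monotonicity of singular value processes appears in \cite{Sn}, and comparison arguments at soft edges appear in \cite{AH, HZ}. Random characteristics are used in \cite{HL, SW}.

We do not obtain a rate of convergence, and we do not identify the non-stationary limits that can occur for bounded $D_N$. For $\beta=2$ these include the hard-edge Pearcey limit of \cite{KMW}.

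The paper is organized as follows. In Section 2 we study the Stieltjes transforms along random characteristics. Section 3 contains the passage from laws of large numbers to single particles. In Section 4 we prove Theorem \ref{main} and its corollaries, and we apply them to the Marchenko-Pastur and Wachter regimes and to random matrices. Section 5 gives a sufficient condition in the noncompact case. The estimates for stationary Laguerre processes are proved in the appendix.

\section{Stieltjes transforms of the empirical distributions and their characteristics}

In this section the system is of compact type. Constants $C$ depend only on $\kappa$ and $a$.

For $y>0$ put $\varphi_i:=y/(y+\lambda_i)$, $u:=\sum_i\varphi_i$ and $w:=\sum_i\varphi_i^2$. We write $u(t,y)$, $w(t,y)$ for their values at $\lambda(t)$. Up to normalization, $u/y$ is the Stieltjes transform at $-y$. With $\fd:=y\partial_y$ we have $\fd\varphi_i=\varphi_i(1-\varphi_i)=\lambda_i\varphi_i^2/y$. As $\eps\lambda_i\le1$, this gives
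\begin{equation}\label{elem}
\rho:=\fd u=u-w\in[0,u],\qquad \eps\rho\le w/y,\qquad \fd(u/y)=-w/y,\qquad 0\le\fd w\le2w .
\end{equation}
Regarding $y,u>0$ as independent variables, we define
\begin{gather*}
\cH(y,u):=\Bigl(\frac1y+\eps\Bigr)u^2+\omega u,\qquad \chi(y,u):=\frac{u^2}{y\cH}\in]0,1],\\
\tau(y,u):=\int_0^u\frac{dv}{\cH-\omega v-\eps v^2}=\int_0^1\frac{ds}{Q(s)},\qquad Q(s):=\frac uy+(1-s)\omega+(1-s^2)\eps u .
\end{gather*}
Thus $H(y)=\cH(y,u(0,y))$ and $T(y)=\tau(y,u(0,y))$. We have $u/y=\chi\cH/u$ and $\omega+\eps u=(1-\chi)\cH/u$. Hence $\max(\chi,1-s)\le uQ(s)/\cH\le1$, and therefore
\begin{equation}\label{taubound}
\frac u\cH\le\tau\le\frac{u}{\chi\cH}=\frac yu,\qquad \tau\le4\chi^{-1/4}\,\frac u\cH .
\end{equation}

\begin{lemma}\label{det}
The functions in \eqref{data} satisfy $|\fd H|\le2H$ and $\fd T\ge w/(16H)$. Moreover, $T(\infty)=\infty$ and
$$T(0+)=\int_0^1\frac{ds}{\sum_i\lambda_i(0)^{-1}+(1-s)\omega},$$
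which is $0$ if $\lambda_1(0)=0$.
\end{lemma}

\begin{proof}
The first bound follows from $0\le\fd u\le u$. By \eqref{elem}, $\fd Q(s)=-w/y+(1-s^2)\eps\rho\le-s^2w/y$. We also have $Q(s)\le u/y+2(1-s)H/u$ and $u/y\le H/u$. Hence
$$\fd T\ge\frac{w}{4y}\int_{1/2}^1\frac{ds}{(u/y+2(1-s)H/u)^2}=\frac{w}{4y}\cdot\frac{1}{2(u/y)(u/y+H/u)}\ge\frac{w}{16H}.$$
The two limits are read off from $Q$.
\end{proof}

Let $\cL$ be the generator of \eqref{sde}, and put $g:=\sum_i\log(y+\lambda_i)$. We have
$$\frac{\sigma(\lambda_i)}{(y+\lambda_i)^2}=\frac{\varphi_i(1-\varphi_i)}y-\eps(1-\varphi_i)^2,\qquad
\frac1{\lambda_i-\lambda_j}\Bigl(\frac{\sigma(\lambda_i)}{y+\lambda_i}-\frac{\sigma(\lambda_j)}{y+\lambda_j}\Bigr)=\Bigl(\frac1y+\eps\Bigr)\varphi_i\varphi_j-\eps .$$
Summation yields
\begin{equation}\label{Lg}
\begin{gathered}
\cL g=\cH(y,u)+\Psi-\omega N-\eps N(N-1-1/\kappa),\\
\Psi:=\Bigl(\frac1\kappa-1\Bigr)\Bigl(\frac1y+\eps\Bigr)w+\Bigl(a+1-\frac1\kappa\Bigr)\frac uy-\frac{2\eps u}\kappa .
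\end{gathered}
\end{equation}
By the formula for $\fd\varphi_i$, both $\fd\Psi$ and $\fd^2\Psi$ have the form $y^{-1}\sum_i\varphi_i^2P(\varphi_i,\eps\lambda_i)$ with fixed polynomials $P$. Thus $|\fd\Psi|+|\fd^2\Psi|\le Cw/y$. Since $u=\fd g$ and $\cL$ commutes with $\fd$, we obtain
\begin{equation}\label{Lu}
\begin{split}
\cL u&=-u^2/y+\cH_u\,\fd u+\fd\Psi,\\
\cL w&=-2w^2/y-2\eps\rho^2+\cH_u\,\fd w+\fd\Psi-\fd^2\Psi,
\end{split}
\end{equation}
where $\cH_u:=\partial_u\cH=2u/y+2\eps u+\omega$. The second line follows from the first because $w=u-\fd u$.

The \emph{characteristic} starting in $y_0>0$ is the adapted solution of
$$\dot y_t=-y_t\,\cH_u\bigl(y_t,u(t,y_t)\bigr).$$
Along it we write $u_t:=u(t,y_t)$, $w_t:=w(t,y_t)$, $H_t:=\cH(y_t,u_t)$ and $T_t:=t+\tau(y_t,u_t)$. In particular, $H_0=H(y_0)$ and $T_0=T(y_0)$. Without the error terms, $H_t$ and $T_t$ would be constant. The point of the next lemma is that their errors are bounded in terms of $\log w_0$, uniformly in $N$, in the parameters and in the elapsed time.

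\begin{lemma}\label{char}
There is a constant $U_0\ge1$ with the following property. Let $U_0\le U<u_0$, put $\ell:=\log(e+w_0)$, and let $\zeta$ be the first time with $u_t\le U$ or $|\log(H_t/H_0)|\ge1$. Then $\zeta$ is bounded, and for all $s\ge0$,
$$\E\sup_{t\le\zeta}\Bigl|\log\frac{H_t}{H_0}\Bigr|\le\frac{C\ell}U,\qquad
\E\sup_{t\le\zeta}|T_t-T_0|\le\frac{C\ell}{H_0},\qquad \E\log(1+w_{s\wedge\zeta})\le C\ell .$$
\end{lemma}

\begin{proof}
Up to time $\zeta$ we have $y_t\ge U^2/(eH_0)$ and $\dot y_t\le-2U$. Hence $\zeta$ is bounded, and all stochastic integrals below are true martingales.

Put $dI:=(w_t/y_t)\,dt$. The motion of $y_t$ cancels the terms with $\cH_u$ in \eqref{Lu}. Therefore
\begin{equation}\label{du}
du=-\frac{u^2}{y}\,dt+O(dI)+dM,\qquad dw=-\Bigl(\frac{2w^2}y+2\eps\rho^2\Bigr)dt+O(dI)+dM',
\end{equation}
with martingales $M,M'$. Since $\sigma(\lambda_i)(\partial\varphi_i/\partial\lambda_i)^2\le\lambda_i\varphi_i^4/y^2\le\varphi_i^2/y$, we have $d\langle M\rangle\le C\,dI$. For a smooth function $F(y,u)$, It\^o's formula now gives
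\begin{equation}\label{ito}
dF=VF\,dt+O\bigl((|F_u|+|F_{uu}|)\,dI\bigr)+F_u\,dM,\qquad V:=-y\cH_u\partial_y-\frac{u^2}y\,\partial_u .
\end{equation}
Direct differentiation shows that
$$V\cH=0,\qquad V\tau=-1,\qquad V\chi=(2\eps u+\omega)\chi\ge(1-\chi)u/y .$$

We first bound $I$. For $F=1/u$ the drift in \eqref{ito} is $y^{-1}(1+O(1/u))\ge1/(2y)$ if $U_0$ is large. Hence $\E\int_0^\zeta dt/y_t\le2/U$. By \eqref{du} and concavity, the drift of $\log(1+w_t)$ is at most
$$\frac{-2w^2+Cw}{y(1+w)}\le\frac{C+1-w}{y}.$$
It follows that $\E\log(1+w_{s\wedge\zeta})+\E I_{s\wedge\zeta}\le C\ell$. This proves the third estimate and $\E I_\zeta\le C\ell$.

For $F=\log\cH$ we have $|F_u|+|F_{uu}|\le C/u\le C/U$. The first estimate thus follows from \eqref{ito} and Doob's inequality.

Next take $F=\sqrt\chi\in]0,1]$. As $1/\chi=1+\eps y+\omega y/u$, we have $|F_u|+|F_{uu}|\le C$. Moreover, $VF\ge\frac12\chi^{-1/2}(1-\chi)w/y$. Taking expectations in \eqref{ito} gives $\E\int_0^\zeta\chi^{-1/2}(1-\chi)\,dI\le C\ell$. Since $\chi^{-1/2}\le1+\chi^{-1/2}(1-\chi)$, we obtain
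\begin{equation}\label{chi}
\E\int_0^\zeta\chi^{-1/2}\,dI\le C\ell .
\end{equation}

Finally, $Q(s)$ is affine in $u$ with nonnegative coefficients, so $|\tau_u|\le\tau/u$ and $|\tau_{uu}|\le2\tau/u^2$. By \eqref{taubound}, both are at most $C\chi^{-1/4}/H_0$ up to time $\zeta$. The second estimate now follows from \eqref{ito} with $F=\tau$, from \eqref{chi}, and from Doob's inequality.
\end{proof}

\section{From laws of large numbers to Bessel-type limit theorems}

We pass to the coordinates $X_i\ge0$ defined by $\lambda_i=\eps^{-1}\sin^2(\sqrt\eps X_i/2)$. This means $\lambda_i=X_i^2/4$ for $\eps=0$, and the sine becomes a hyperbolic sine for $\eps<0$. Then \eqref{sde} reads
\begin{equation}\label{sdeX}
dX_i=\sqrt{2/\kappa}\;dB_i+\Bigl(\frac{\gamma/2-(\omega-\eps/\kappa)\lambda_i}{\sqrt{\sigma(\lambda_i)}}+\sum_{j:\,j\ne i}\frac{2\sqrt{\sigma(\lambda_i)}}{\lambda_i-\lambda_j}\Bigr)dt+dL_i .
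\end{equation}
The interaction terms can be written as
\begin{equation}\label{cot}
\frac{2\sqrt{\sigma(\lambda_i)}}{\lambda_i-\lambda_j}=\sqrt\eps\cot\frac{\sqrt\eps(X_i-X_j)}2+\sqrt\eps\cot\frac{\sqrt\eps(X_i+X_j)}2 .
\end{equation}
The drift is minus the gradient of a convex function, up to a Lipschitz term if $\eps<0$.

We use the following known facts; see \cite{CeL, De, Sch} and \cite[Sections 2--4]{Le}, and \cite{AVW} for $\kappa=\infty$. Equation \eqref{sdeX} has a unique strong solution for each starting point. Each term of the drift is locally integrable in time, and the process spends no time on the boundary. The term $L_i$ is the normal reflection at the endpoints of the interval, and there is no reflection term at collisions.

From now on, $B_1,B_2,\dots$ are fixed independent two-sided Brownian motions. We put
$$f(x,x'):=\frac{4x}{x^2-x'^2}=\frac2{x-x'}+\frac2{x+x'}.$$

\begin{definition}\label{flat}
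Let $K=K_N\to\infty$ be integers and let $c\in[1/2,3/2]$. Consider a sequence of systems $X=X^N$ of continuous random paths $0\le X_1\le X_2\le\dots$. We call it \emph{flat on the scale $K$ with slope $c$} if, for all $R,\delta>0$ and all sufficiently large integers $r$, the following holds on $[-RK,RK]$ with probability tending to $1$.
\begin{enumerate}
\item[(F1)] $|X_j(t)-c\pi j|\le\delta K$ for all $j\le rK$.
\item[(F2)] We have $0<X_1<\dots<X_{rK}$ for almost all $t$, and for $i\le K$,
$$dX_i=\sqrt{2/\kappa}\;dB_i+\Bigl(\frac\gamma{X_i}+\sum_{j\le rK,\,j\ne i}f(X_i,X_j)+\frac{X_i}K\,e_i(t)\Bigr)dt+dL_i .$$
Here all drift terms are integrable, $|e_i|\le\delta$, and $L_i$ is continuous, nondecreasing, and grows only when $X_i=0$.
\end{enumerate}
If no slope is mentioned, then $c=1$.
\end{definition}

Condition (F1) is a law of large numbers. Condition (F2) says that all forces other than the local logarithmic repulsion are negligible on the scale $K$. For our processes, both follow from the convergence of the Stieltjes transforms on the negative axis.

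\begin{lemma}\label{stieltjes}
Let $\lambda^N$ solve \eqref{sde}, driven by the $B_i$, with real parameters satisfying $\eps_NK^2\to0$ and $\omega_NK\to0$. Assume that for all $R,\theta>0$,
\begin{equation}\label{lln}
\sup_{|t|\le RK}\bigl|u(t,\theta^2K^2)/K-\theta/c\bigr|\to0\qquad\text{in probability.}
\end{equation}
Then $X^N$ is flat on the scale $K$ with slope $c$.
\end{lemma}

\begin{proof}
By passing to subsequences, we may assume that \eqref{lln} holds almost surely for all rational $\theta$. Fix a sample point and arbitrary times $s_N\in[-RK,RK]$, and put $\nu_N:=K^{-1}\sum_j\delta_{\lambda_j(s_N)/K^2}$. Then
$$\int\frac{\theta^2}{\theta^2+\lambda}\,d\nu_N(\lambda)\to\frac\theta c=\int_0^\infty\frac{\theta^2}{\theta^2+\lambda}\,\frac{d\lambda}{c\pi\sqrt\lambda}.$$
The measures $(1+\lambda)^{-1}\nu_N$ on the compact space $[0,\infty]$ are bounded, and these integrals determine their limit points. Hence $\nu_N([0,s])\to2\sqrt s/(c\pi)$ for all $s>0$. This gives $2\sqrt{\lambda_j}=c\pi j+o(K)$ uniformly in $j\le rK$. As $\eps K^2\to0$, (F1) follows.

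Now let $i\le K$. The first drift term in \eqref{sdeX} equals $\gamma/X_i+O((|\omega|+|\eps|)X_i)$. The function $x\mapsto\sqrt\eps\cot(\sqrt\eps x/2)-2/x$ is odd and has derivative $O(|\eps|)$ for $|x|=O(K)$. So for $j\le rK$, the expression \eqref{cot} equals $f(X_i,X_j)+O(|\eps|X_i)$. All these errors add up to $o(X_i/K)$.

For $j>rK$ and large $r$, (F1) gives $\lambda_j-\lambda_i\ge(\lambda_j+r^2K^2)/6$. The terms with $j>rK$ therefore contribute at most
$$CX_i\,\frac{u(t,r^2K^2)}{r^2K^2}\le\frac{C'X_i}{rK}$$
in absolute value. This proves (F2).
\end{proof}

We shall compare with stationary Laguerre processes. The following lemma is proved in the appendix.

\begin{lemma}\label{reference}
For $n\in\mathbb N$ and $c\in[1/2,3/2]$, equation \eqref{sdeX} with $N=n$, $\eps=0$, $\omega=1/(c^2n)$ has a stationary solution $Z^{n,c}$ on $\R$ which is a function of $B_1,\dots,B_n$. It has the same law as $cZ^{n,1}(\,\cdot\,/c^2)$. Moreover:
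\begin{enumerate}
\item[\rm(a)] For each $i$, the laws of the $Z_i^{n,c}$ on $C(\R)$ are tight, uniformly in $n\ge i$ and $c$.
\item[\rm(b)] If $K\to\infty$ and $K/n\to0$, then $Z^{n,c}$ is flat on the scale $K$ with slope $c$, and the random variables $\max_{j\le K}Z_j^{n,c}(0)/j$ are tight.
\end{enumerate}
\end{lemma}

The next result is the central step. It turns the errors $o(K)$ in (F1) into errors $1/K$.

\begin{proposition}\label{trap}
Let $X$ be flat on the scale $K$, and let $n:=K^2$ and $\eta\in]0,1/2]$. Then, with probability tending to $1$,
$$Z_i^{n,1-\eta}(t)-\frac1K\le X_i(t)\le Z_i^{n,1+\eta}(t)+\frac1K\qquad(i\le K,\ |t|\le K).$$
\end{proposition}

\begin{proof}
Let $(x,z)$ be one of the pairs $(Z^{n,1-\eta},X)$ and $(X,Z^{n,1+\eta})$, and let $Z$ denote its stationary member. Put
$$m(t):=\max_{i\le K}\,(x_i(t)-z_i(t)),\qquad \Theta(t):=1\vee\max_{j\le K}Z_j(t)/j .$$
We have to show that $m\le1/K$ on $[-K,K]$. Below, $c_1,c_2,c_3>0$ are absolute constants.

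Let $R>1$ and $\delta\le\eta$, let $r\ge2$ be large, and assume that (F1) and (F2) hold for both systems. Then, on $[-RK,RK]$,
\begin{equation}\label{apriori}
x_j,z_j\le11K\quad(j\le2K),\qquad z_j\ge2K\ \text{ and }\ z_j-x_j\ge\eta K\quad(K\le j\le rK).
\end{equation}
The Brownian motions cancel in $d_j:=x_j-z_j$ for $j\le K$. Hence $m$ is continuous and of finite variation, and $dm$ equals the differential of $d_i$, where $i=i(t)$ is the first maximizing index. We estimate it on the set $\{m>0\}$. There $x_i\ge m>0$, so the reflection term of $x_i$ vanishes. The reflection term of $z_i$ and the difference $\gamma/x_i-\gamma/z_i$ contribute nonpositively. The terms with $e_i$ contribute at most $2\delta x_i/K$.

We turn to the interactions, at a time without collisions. For $j\ne i$ put $A_j^\pm:=(x_i\pm x_j)(z_i\pm z_j)$. Then $A_j^->0$ and $A_j^+-A_j^-=2(x_iz_j+x_jz_i)\ge0$, and
\begin{equation}\label{identity}
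\Delta_j:=f(x_i,x_j)-f(z_i,z_j)=-2(m-d_j)\Bigl(\frac1{A_j^-}-\frac1{A_j^+}\Bigr)-\frac{4m}{A_j^+}.
\end{equation}
By \eqref{apriori} we have $d_j\le m$ for all $j\le rK$. So all $\Delta_j$ are nonpositive. We need two quantitative bounds.

For $K<j\le2K$, \eqref{apriori} gives $m-d_j\ge\eta K$, $A_j^+-A_j^-\ge4x_iK$ and $A_j^+\le(22K)^2$. Hence
\begin{equation}\label{gain1}
\sum_{K<j\le2K}\Delta_j\le-c_1\eta\,x_i/K .
\end{equation}

For $j\le K$, $j\neq i$, we claim that $\Delta_j\le-4m/(2x_i+Z_j)^2$. If $j<i$, this follows from $A_j^+\le4x_i^2$. Now let $j>i$ and put $\tilde z:=\min(x_j,z_j)>z_i$. Since $f(z_i,\cdot)$ is nondecreasing on $]z_i,\infty[$, replacing $z_j$ by $\tilde z$ does not decrease $\Delta_j$. After this replacement \eqref{identity} still applies, with $0\le x_j-\tilde z\le m\le x_i$. So $A_j^+\le(2x_i+\tilde z)^2$, and the claim follows from $\tilde z\le Z_j$. Using $Z_j\le\Theta j$ and $x_i\le11K$, we get
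\begin{equation}\label{gain2}
\sum_{j\le K,\,j\ne i}\Delta_j\le-\frac{4m}{\Theta^2}\sum_{j=2}^K\frac1{(2x_i+j)^2}\le-\frac{c_2\,m}{\Theta^2(1+x_i)} .
\end{equation}

We now fix $\delta:=\eta\min(1,c_1/4)$. By \eqref{gain1} and \eqref{gain2},
$$dm\le-\Bigl(\frac{c_2\,m}{\Theta^2(1+x_i)}+\frac{c_1\eta\,x_i}{2K}\Bigr)dt\qquad\text{on }\{m>0\}.$$
In particular, $m$ does not increase while it is positive. Let $m\ge1/K$. If $x_i\ge1$, then $m/(1+x_i)+x_i/K\ge\sqrt{2m/K}$. If $x_i<1$, then $m/(1+x_i)\ge\frac12\sqrt{m/K}$. Therefore
$$d\sqrt{m/K}\le-\frac{c_3\eta}{K\,\Theta^2}\,dt\qquad\text{on }\{m\ge1/K\}.$$
Since $m(-RK)\le11K$, we conclude that $m\le1/K$ on $[-K,K]$ provided that
\begin{equation}\label{theta}
\int_{-RK}^{-K}\Theta(t)^{-2}\,dt\ge\frac{4K}{c_3\eta}.
\end{equation}

Let $\vartheta>0$. By Lemma \ref{reference}(b) there is $\Theta_0$ with $\mathbb P(\Theta(0)>\Theta_0)\le\vartheta$ for all $N$. By stationarity and Markov's inequality, with probability at least $1-2\vartheta$ we have $\Theta\le\Theta_0$ on at least half of $[-RK,-K]$. In this case \eqref{theta} holds for $R:=1+8\Theta_0^2/(c_3\eta)$. As $\vartheta$ is arbitrary, the proof is complete.
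\end{proof}

\begin{theorem}\label{principle}
There is a continuous stationary process $\Lambda$, which is a function of $B_1,B_2,\dots$, with the following property. If $X^N$ is flat on some scale $K_N\to\infty$, then for all $i$ and $S>0$,
$$\sup_{|t|\le S}\bigl|X_i^N(t)-2\sqrt{\Lambda_i(t)}\bigr|\to0\qquad\text{in probability.}$$
This process $\Lambda$ has the properties stated in Proposition \ref{limit}.
\end{theorem}

\begin{proof}
Let $X$ and $X'$ be flat on the same scale $K$. Fix $i$, and put $Z^\pm:=Z_i^{K^2,1\pm\eta}$. By Proposition \ref{trap}, with probability tending to $1$,
\begin{equation}\label{gap}
|X_i-X_i'|\le Z^+-Z^-+2/K\qquad\text{on }[-K,K].
\end{equation}
Let $\psi(x):=x/(1+x)$. As $Z^\pm(t)$ has the law of $(1\pm\eta)Z_i^{K^2,1}(0)$, we have
$$\E\bigl[\psi(Z^+(t))-\psi(Z^-(t))\bigr]\le\eta .$$
By \eqref{gap}, the negative part of this difference tends to $0$ in probability. Hence $\limsup_N\E|\psi(Z^+(t))-\psi(Z^-(t))|\le\eta$ for each $t$. Together with the tightness in Lemma \ref{reference}(a), this shows that $\sup_{|t|\le S}|Z^+-Z^-|$ tends to $0$ in probability when first $N\to\infty$ and then $\eta\to0$. So $X_i-X_i'\to0$ in probability, locally uniformly.

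We apply this to $X=Z^{n,1}$ and $X'=Z^{n',1}$, for arbitrary sequences $n,n'\to\infty$ and $K:=\lfloor\sqrt{\min(n,n')}\rfloor$. It follows that $(Z_i^{n,1})_n$ is a Cauchy sequence in probability in $C(\R)$. We denote its limit by $2\sqrt{\Lambda_i}$. For a general flat sequence $X$, we take $X'=Z^{K^2,1}$.

It remains to identify $\Lambda(0)$. For $\kappa<\infty$, the points $Z_i^{n,1}(0)^2/(4n)$ have a density proportional to
$$\prod_i\lambda_i^{\beta(a+1)/2-1}e^{-\beta\lambda_i/2}\prod_{i<j}|\lambda_i-\lambda_j|^\beta .$$
By \cite[Theorem 1]{RR}, the smallest of these points, multiplied by $n$, converge jointly in distribution to the smallest eigenvalues of the stochastic Bessel operator. For $\kappa=\infty$ the points are the zeros of the Laguerre polynomial $L_n^{(a)}$, and we use \cite[Theorem 8.1.3]{Sz}.
\end{proof}

\section{Bessel-type limit theorems in the compact case}

Under the scaling $\lambda\mapsto c\lambda(\cdot/c)$, the quantities $y$ and $T$ are multiplied by $c$, and $H$ is divided by $c$. The quantities $u$, $w$ and $D_N$ do not change.

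\begin{proof}[Proof of Theorem \ref{main}, $(1)\Rightarrow(2)$]
After rescaling we may assume $h_N=1$. Put $D:=D_N$, $K:=\lfloor\sqrt D\rfloor$ and $U:=\sqrt K$. Since $u(y_N)\ge D$ and $H(y_N)=1$, we have
\begin{equation}\label{small}
\omega\le1/D,\qquad\eps\le1/D^2,\qquad t_N\ge D,
\end{equation}
where the last bound uses \eqref{taubound}. We realize the process such that, after a time shift by $t_N$, it is driven by the $B_i$. By Lemma \ref{stieltjes} and Theorem \ref{principle}, it suffices to prove \eqref{lln} with $c=1$ for the shifted process.

For $|\log(y/y_N)|\le1$, \eqref{elem} and Lemma \ref{det} give $e^{-2}D\le w(y)\le e^2D$ and $\fd T(y)\ge D/(16e^4)$. Hence, for fixed $\xi\in\R$ and large $N$, there is $y_0$ with
$$T(y_0)=t_N+\xi K,\qquad y_0/y_N\to1,\qquad H(y_0)\to1 .$$
We apply Lemma \ref{char} to the characteristic starting in $y_0$. Here $\ell=O(\log D)=o(U)$. So, with errors that tend to $0$ in probability,
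\begin{equation}\label{conserved}
H_t=1+o(1),\qquad t+\tau(y_t,u_t)=t_N+\xi K+o(K)\qquad\text{uniformly in }t\le\zeta .
\end{equation}
In particular, $u_\zeta=U$ with probability tending to $1$.

Whenever $u_t=O(K)$, \eqref{small} gives $1-\chi=(\omega u_t+\eps u_t^2)/H_t=o(1)$. Then \eqref{taubound} and the definition of $\chi$ show that $\tau$, $u_t$ and $\sqrt{y_t}$ agree up to factors $1+o(1)$. For $t=\zeta$ this yields $\zeta=t_N+\xi K+o(K)$. For $t_N-RK\le t\le\zeta$ we have $u_t\le H_t\tau=O(K)$. So, for each $\delta>0$,
\begin{equation}\label{line}
\sqrt{y_t}=t_N+\xi K-t+o(K),\qquad u(t,y_t)=t_N+\xi K-t+o(K),
\end{equation}
uniformly in $t_N-RK\le t\le t_N+(\xi-\delta)K$.

Now fix $R,\theta>0$ and $\delta<\theta/4$. We use \eqref{line} for the finitely many $\xi\in\delta\mathbb Z$ with $|\xi|\le R+2\theta$. For each $t$ with $|t-t_N|\le RK$, one of these $\xi$ has $t_N+\xi K-t\in[(\theta-2\delta)K,(\theta-\delta)K]$, and another one has $t_N+\xi K-t\in[(\theta+\delta)K,(\theta+2\delta)K]$. The two characteristics enclose the point $\theta^2K^2$ at time $t$. As $u(t,\cdot)$ is nondecreasing, we obtain $|u(t,\theta^2K^2)-\theta K|\le3\delta K$ for all such $t$, with probability tending to $1$. This proves \eqref{lln}.
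\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, $(2)\Rightarrow(1)$]
After rescaling we may assume $c_N=1$, so that $t_N\to\infty$. Suppose that $D_N\le D$ along a subsequence. Let $L>e^2D$ be a large constant.

The function $w$ in \eqref{data} increases continuously from $w(0+)\le D$ to $N$. So for $N>L$ there is $y_0$ with $w(y_0)=L$. By \eqref{elem} we have $w(y_0/e)>D$, and thus $T(y_0/e)>t_N$. Lemma \ref{det} on $[y_0/e,y_0]$ now gives
\begin{equation}\label{late}
T_0\ge t_N+\frac{L}{16e^4H_0}.
\end{equation}

We apply Lemma \ref{char} with $U:=\sqrt L$. If $L$ is large, then with probability at least $7/8$ we have $u_\zeta=U$ and $|T_\zeta-T_0|\le\sqrt L/H_0$. Since $u_0\ge L$,
$$\omega U+\eps U^2\le\frac U{u_0}H_0\le\frac{H_0}{\sqrt L}.$$
So $\chi\ge1/2$ at time $\zeta$, and $\tau(y_\zeta,u_\zeta)\le2e\sqrt L/H_0$ by \eqref{taubound}. Together with \eqref{late}, this shows that $\zeta>t_N$ on the event above, if $L$ is large enough. We fix such an $L$.

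Let $S>0$ and $t_N>S$. As $\dot y_t\le-1$ up to time $\zeta$, we have $y_{t_N-S}\ge S$ on this event. By the third estimate in Lemma \ref{char}, there is a constant $W$, independent of $S$ and $N$, such that $w_{(t_N-S)\wedge\zeta}\le W$ with probability at least $7/8$. Hence $w(t_N-S,S)\le W$ with probability at least $3/4$. Each particle in $[0,S]$ contributes at least $1/4$ to this sum. For $k:=\lfloor4W\rfloor+1$ we obtain
$$\mathbb P\bigl(\lambda_k^N(t_N-S)\ge S\bigr)\ge3/4 .$$
Now (2) and the stationarity of $\Lambda$ give $\mathbb P(\Lambda_k(0)\ge S)\ge3/4$ for all $S$. This is a contradiction.
\end{proof}

The second proof uses only that the limit is stationary. So if (1) fails, then no rescaling as in (2) converges to any stationary ensemble of infinitely many finite lines.

\begin{proof}[Proof of Corollary \ref{short}]
For $y:=k_Nt_N/2$ we have $u(y)\ge k_N/2$ and $w(y)\ge k_N/4$. By \eqref{taubound}, $T(y)\le y/u(y)\le t_N$. Hence $y_N\ge y$ and $D_N\ge k_N/4$.

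Under the additional assumptions, if $N^2t_N\to\infty$, we can take $k_N$ of order $\min(N,N^2t_N)$. Conversely, these assumptions give $u(y)=O(\min(N,N\sqrt y))$ and $\omega=O(N)$, and thus $H=O(N^2)$. By \eqref{taubound}, $D_N\le u(y_N)\le h_Nt_N=O(N^2t_N)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{worst}]
Write $\omega=\omega_N$. For each starting point we have $u(y)/y\ge N/(1+y)$ and $w(y)\ge Ny^2/(1+y)^2$. The first bound gives
$$T(y)\le\frac1\omega\log\Bigl(1+\frac{\omega(1+y)}N\Bigr)\le t_N^*+\frac y{N+\omega}.$$
Thus $y_N\ge(N+\omega)(t_N-t_N^*)$, and the condition implies $D_N\to\infty$.

Conversely, take the starting point $\lambda(0)=(1,\dots,1)$. Then $T(0+)=t_N^*$, $w(y)=Ny^2/(1+y)^2$ and $H(y)=(N+\omega)Ny/(1+y)$. Lemma \ref{det} yields
$$(N+\omega)(t_N-t_N^*)\ge\tfrac1{16}\log(1+y_N).$$
Since $D_N\to\infty$ implies $\sqrt N\,y_N\to\infty$, the condition follows.
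\end{proof}

\begin{example}[Marchenko-Pastur and Wachter regimes]\label{macro}
Consider \eqref{jacobi} with $p_N=N+a$ and $s_N:=p_N+q_N$, and assume that $N/s_N\to\alpha\in[0,1/2]$. The case $\alpha=0$ is the Marchenko-Pastur regime of \cite{AVW} with $\hat p=1$, and $\alpha>0$ is the Wachter regime. Assume only that the empirical distributions of the points $s_N\lambda_i(0)/N$ converge weakly to a probability measure $\mu$ on $[0,\infty[$. Put $G(y):=\int(y+\lambda)^{-1}d\mu(\lambda)$. Then
\begin{align*}
s_N\,T(Ny/s_N)&\to\mathcal T(y):=\int_0^1\frac{ds}{G(y)+(1-s)(1-2\alpha)+(1-s^2)\alpha yG(y)},\\
\frac{H(Ny/s_N)}{Ns_N}&\to\mathfrak h(y):=yG(y)\bigl(G(y)+1-2\alpha+\alpha yG(y)\bigr),
\end{align*}
and $w(Ny/s_N)/N$ has a positive limit. By Lemma \ref{det}, $\mathcal T$ increases strictly to $\infty$, starting from the finite value
$$t_*:=\int_0^1\frac{ds}{G(0+)+(1-s)(1-2\alpha)} .$$
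So for every $\mu$ and every $t>t_*$, statement (2) of Theorem \ref{main} holds at the times $t_N=t/s_N$, with $c_N=Ns_N\,\mathfrak h(\mathcal T^{-1}(t))$. If $\int\lambda^{-1}d\mu(\lambda)=\infty$, then $t_*=0$.
\end{example}

\begin{example}[Smallest singular values]
Let $a\in\mathbb N_0$, and let $A_N$ be arbitrary deterministic $N\times(N+a)$ matrices over $\R$ or $\mathbb C$. Let $G_N$ have independent standard Gaussian entries in the same field, and put $\kappa=1/2$ or $\kappa=1$, respectively. The squared singular values of $A_N+\sqrt{t}\,G_N$ have the law of the solution of \eqref{sde} at time $t$, with $\eps=\omega=0$; see \cite{Br, KO}. Here
$$\operatorname{tr}(A_NA_N^*+y_N)^{-1}=\frac1{t_N},\qquad h_N=\frac{y_N}{t_N^2},\qquad D_N=y_N^2\operatorname{tr}(A_NA_N^*+y_N)^{-2}.$$
If $D_N\to\infty$, then the smallest squared singular values of $A_N+\sqrt{t_N}\,G_N$, multiplied by $h_N$, converge jointly in distribution to $\Lambda_1(0),\Lambda_2(0),\dots$. For $A_N=z_NI$ and $t_N=1/N$, the condition reads $\sqrt N(1-|z_N|^2)\to+\infty$. This agrees with the known transition scale for shifted Ginibre matrices \cite{CES}.
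\end{example}

\section{Limit theorems in the noncompact case}

The noncompact Jacobi process of \cite[Section 5]{AVW} lives on $[1,\infty[^N$. With $\lambda_i:=(x_i-1)/2$ it solves \eqref{sde} with $\eps=-1$, $a=q-N$ and $\omega=-(p+q-2N+2)$. We allow all $\eps<0$ and $\omega\le0$. We keep the definitions \eqref{data}, where $T(y)$ is defined only if $H(y)>0$. In this case we obtain a sufficient condition.

\begin{theorem}\label{noncompact}
Let $\lambda^N$ solve \eqref{sde} with $\eps_N<0$, $\omega_N\le0$ and arbitrary starting points. Let $y_N>0$ satisfy $h_N:=H(y_N)>0$, and put $t_N:=T(y_N)$. Assume that
$$\frac{u(y_N)^2}{y_N}=O(h_N)\qquad\text{and}\qquad\frac{w(y_N)}{\log(e+u(y_N))}\to\infty .$$
Then $h_Nt_N\to\infty$, and $\bigl(h_N\lambda_i^N(t_N+t/h_N)\bigr)_{i\ge1,\,t\in\R}$ converges in distribution to $\Lambda$.
\end{theorem}

\begin{proof}
Assume $h_N=1$. Put $D:=w(y_N)$, $\ell:=\log(e+u(y_N))$, $K:=\lfloor\sqrt{D\ell}\rfloor$ and $U:=\sqrt{K\ell}$, so that $\ell\ll U\ll K\ll D$. Constants may now depend on the first hypothesis. If $\cH>0$, then
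\begin{equation}\label{nc}
|\eps|y<1,\qquad\chi=1+\frac{|\omega|u+|\eps|u^2}\cH,\qquad\frac\cH u\le Q(s)\le\frac uy,\qquad\frac u{\chi\cH}\le\tau\le\frac u\cH .
\end{equation}
As $\chi\le C$ at $y_N$, we get $|\omega|\le C/u(y_N)$, $|\eps|\le C/u(y_N)^2$ and $t_N\ge D/C$. These bounds replace \eqref{small}.

Where $H>0$, we have $|\fd H|\le3u^2/y$. Also $\fd Q\le-w/y$, which gives $\fd T\ge w/(\chi H)$. Hence, for fixed $\xi$, there is again a point $y_0$ with $T(y_0)=t_N+\xi K$, $y_0/y_N\to1$ and $H(y_0)\to1$.

Consider the characteristic starting in $y_0$. Let $\zeta$ be the first time with $u_t\notin\,]U,2u_0[$ or $|\log(H_t/H_0)|\ge1$. Up to time $\zeta$ we have $\chi\le C$, and $\cH_u=2\cH/u+|\omega|$ gives $\dot y_t\le-2U/C$. So $\zeta$ is bounded.

The identities \eqref{Lg}, \eqref{Lu}, $V\cH=0$ and $V\tau=-1$ hold for all real $\eps,\omega$. Since $|\eps|y<1$, we have $|\fd\Psi|\le Cu/y$ and $\sigma(\lambda_i)\varphi_i^4/y^2\le2\varphi_i^2/y$. So the first equation in \eqref{du}, the bound $d\langle M\rangle\le C\,dI$, and \eqref{ito} hold with $dI:=(u_t/y_t)\,dt$. Taking $F=\log u$ in \eqref{ito} gives $\E I_\zeta\le C\ell$. By \eqref{du} it follows that $\E\sup_{t\le\zeta}(u_t-u_0)\le C\ell$. So the probability that $u_\zeta=2u_0$ tends to $0$.

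Finally, \eqref{nc} and $0\le\partial_uQ\le1/y$ show that, up to time $\zeta$,
$$|\partial_u\log\cH|+|\partial_u^2\log\cH|\le C/U,\qquad|\tau_u|+|\tau_{uu}|\le C .$$
Thus \eqref{ito} and Doob's inequality give \eqref{conserved}. The remainder of the proof of $(1)\Rightarrow(2)$ applies, with \eqref{nc} in place of \eqref{taubound}.
\end{proof}

\begin{example}
Let $q_N=N+a$ and $p_N/N\to\infty$, and define $s_N$, $\mu$ and $G$ as in Example \ref{macro}. This is the noncompact Marchenko-Pastur regime of \cite{AVW} with $\hat q=1$. For $G(y)>1$ we have $s_NT(Ny/s_N)\to\log\bigl(G(y)/(G(y)-1)\bigr)$, and $u$ and $w$ have order $N$. So Theorem \ref{noncompact} applies at the times $t/s_N$ for all $t>0$ with $G(0+)>1/(1-e^{-t})$.
\end{example}

\section{Appendix: Estimates for the stationary Laguerre processes}

\begin{proof}[Proof of Lemma \ref{reference}]
For $\eps=0$ and $\omega>0$, the potential in \eqref{sdeX} is uniformly convex. So the distance between two solutions with the same Brownian motions decays at least like $e^{-\omega t/2}$. Hence the solutions started at time $-s$ in a fixed point converge, for $s\to\infty$, to a stationary solution which is a function of the $B_i$. This solution is reversible, and its marginal is the $\beta$-Laguerre ensemble. For $\kappa=\infty$ it is the constant equilibrium. The scaling relation is clear, so we may take $c=1$ in the estimates below. We write $\lambda=Z^2/4$ and $\Gamma(F,\tilde F):=\kappa^{-1}\sum_i\lambda_i\,\partial_iF\,\partial_i\tilde F$.

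\emph{Increments.} We use the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}. Let $F$ be a smooth function of $\lambda$. Apply It\^o's formula on $[0,S]$ to the process and to its time reversal, which has the same law. The drift terms cancel, and we get
$$2\bigl(F(\lambda(t))-F(\lambda(0))\bigr)=M_t+\hat M_{S-t}-\hat M_S .$$
Here $M$ and $\hat M$ are martingales in their respective filtrations, and their brackets grow at rate $2\Gamma(F,F)$. Therefore
\begin{equation}\label{LZ}
\E\sup_{0\le t\le S}|F(\lambda(t))-F(\lambda(0))|^4\le C\,S^2\,\|\Gamma(F,F)\|_\infty^2 .
\end{equation}
For $F=\sqrt{1+\lambda_i}$ we have $\Gamma(F,F)\le1/(4\kappa)$. By Kolmogorov's criterion, (a) thus follows from the tightness of $Z_i^{n,1}(0)$, which is a consequence of the last step below.

\emph{A second moment bound.} Fix $y\ge1$, and put $P:=u^2/y+u/n-1$. By \eqref{Lg}, $\cL g=P+\Psi$ with $|\Psi|\le Cu/y$. Reversibility gives $\E[P\,\cL g]=-\E\,\Gamma(P,g)$; for $\kappa=\infty$ both sides vanish. We have
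$$|\Gamma(P,g)|\le\frac1\kappa\Bigl(\frac{2u}y+\frac1n\Bigr)\frac uy\le\frac{C(P+1)}y,\qquad|P\Psi|\le\frac{P^2}2+\frac{C(P+1)}y .$$
Hence $\E P^2\le C(1+\E|P|)/y$, and so
\begin{equation}\label{loop}
\E P^2\le C/y .
\end{equation}

\emph{Flatness.} Let $y=\theta^2K^2$ with $K\to\infty$ and $K/n\to0$. By \eqref{loop}, $u(0,y)/K\to\theta$ in probability. For $F=\sqrt{1+u}$ we have $\Gamma(F,F)\le1/(4\kappa y)$. So \eqref{LZ} shows that the oscillation of $F$ on $[-RK,RK]$ tends to $0$ in probability. This proves \eqref{lln} for $c=1$, and by scaling for all $c$. Lemma \ref{stieltjes} now gives the flatness.

\emph{Upper bounds for the particles.} If $y\le n^2$ and $|P|\le1/2$, then $\sqrt y/3\le u\le2\sqrt y$. By \eqref{loop}, with probability at least $1-C4^{-k_0}$ these bounds hold for all $y=4^k\le n^2$ with $k\ge k_0$. Put $b:=4^5$. For $\lambda>by$ we have
$$\frac y{y+\lambda}\le\frac2b\cdot\frac{by}{by+\lambda}.$$
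So on this event, for $y=4^k$ with $k\ge k_0$ and $by\le n^2$,
$$\#\{i:\lambda_i(0)\le by\}\ge u(0,y)-\frac2b\,u(0,by)\ge\frac{\sqrt y}3-\frac{\sqrt y}8\ge\frac{\sqrt y}5 .$$
Given $j\le K$, take the smallest $k\ge k_0$ with $2^k\ge5j$. For large $n$ we get $Z_j^{n,1}(0)\le2^{k+6}\le2^{k_0+10}j$. This proves the tightness in (b).
\end{proof}

\end{document}
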